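\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem*{qs}{Question}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ev}{ev}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\LG}{\mathrm{LG}}
\newcommand{\ab}[1]{\mathcal A_{#1}}
\newcommand{\ATOR}[1]{\mathcal A_{#1}^{\mathrm{tor}}}
\newcommand{\AVOR}[1]{\mathcal A_{#1}^{\mathrm{Vor}}}
\newcommand{\Rb}{\overline{\mathcal R}}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\cX}{\mathcal X}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\V}{\mathbb V}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
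\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\fr}{\mathfrak}
\newcommand{\pu}{\bullet}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\numberwithin{equation}{section}

\begin{document}

\title[Algebraic cohomology of toroidal compactifications]{Algebraic cohomology of toroidal compactifications of $\mathcal A_g$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the rational cohomology of a smooth toroidal compactification of $\ab g$ is spanned by algebraic cycles if and only if $g\le 6$. In genus $7$ we prove the Tate conjecture. In arbitrary genus the cohomology is algebraic in all even degrees $\le 20$, and this bound is sharp. The main tool is a congruence for intersection numbers, which we apply to product loci and to a locus of Prym varieties.
\end{abstract}
\maketitle

\section{Introduction and plan}

In low genus, the cohomology of the toroidal compactifications of the moduli space $\ab g$ of principally polarized abelian varieties comes from algebraic cycles. For $g=2,3$ this was shown by Hulek and Tommasi \cite{HT1}, building on work of Mumford and van der Geer. In genus $4$ they proved that the second Voronoi compactification $\AVOR4$ has no odd cohomology, and that its even cohomology is algebraic outside the middle degree \cite[Theorem 1]{HT2}. The missing Betti number $b_{10}=19$ follows from Ta\"ibi's computation of the Euler number of $\ab4$, see \cite{HT3}. The cohomology of the open spaces $\ab4$ and $\ab5$ was recently determined by Ji and Payne \cite{JP}.

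For arbitrary genus, Canning, Petersen and Ta\"ibi \cite{CPT} proved that the cohomology of a smooth toroidal compactification $\ATOR g$ is of Tate type exactly when $g\le6$. Their results also show that it is always of Tate type in even degree $\le20$. The conjectures of Hodge and Tate predict that these classes are algebraic, but the automorphic methods of \cite{CPT} do not produce cycles.

In this paper we construct the cycles. We show that the cohomology of $\ATOR g$ is algebraic for all $g\le6$ and, for every $g$, in all even degrees $\le 20$. Neither bound can be improved. In genus $7$, where transcendental cohomology first appears, we show that all Tate classes are algebraic. Like \cite{CPT}, our results rely on Arthur's classification \cite{Ar}, and thus on the weighted fundamental lemmas which it assumes.

We do not prove the Hodge conjecture for $\ATOR7$. By Theorem~\ref{genus7} no further cycles are missing, and that conjecture is equivalent to a negative answer to the following question about periods.

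\begin{qs}
Does the orthogonal complement of the algebraic classes in $H^\pu(\ATOR7;\Q)$ contain a non-zero Hodge class?
\end{qs}

As in \cite{HT2,CPT}, the stratification by torus rank reduces the problem to the pure cohomology of local systems on $\ab h$ for $h\le g$. Besides the tautological classes, this consists of two series of residues of Eisenstein series. Using an idea of Rohlfs and Speh \cite{RS}, we show that it suffices to treat a few classes with constant coefficients.

The first series is accounted for by the products $\ab1\times\ab{g-1}$. For local systems on $\ab2$ this was found by Petersen \cite{Pe}. That $\ab1\times\ab5$ is not tautological was discovered by Canning, Oprea and Pandharipande \cite{COP}; see also \cite{GGI} for such cycles in cohomology. The second series begins in $H^{18}(\ab7)$, and we account for its first class by the Prym varieties of double covers of genus $6$ curves with four branch points. In both cases we show that a cycle is not tautological because its tautological projection, in the sense of \cite{CMOP}, has too large a denominator at an irregular prime. For Prym loci, an algorithm computing this projection was given by Len, Molcho and Nabijou \cite{LMN}. We need only one Hodge integral, which we evaluate by hand.

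The paper is organized as follows. In \S\ref{s:main} we deduce the main theorems from the results of the later sections. The pure cohomology of the open strata is described in \S\ref{s:0}. In \S\ref{s:1} we use the boundary of torus rank $1$ to prove the congruence and apply it. Two further classes in genus $7$ require the cusps of torus rank $2$ and $3$, which are treated in \S\ref{s:23}. The Hodge integral is computed in the appendix.

\subsection*{Notation}
\

\smallskip
\begin{tabular}{lp{9.3cm}}
$\cX_g^s$ & $s$-th fibre power of the universal family over $\ab g$\\
$\ATOR g$ & any toroidal compactification which is smooth as a stack\\
$\V_\mu$ & symplectic local system attached to the partition $\mu$\\
$W^k(h,\mu)$ & the pure part $W_kH^{k-|\mu|}(\ab h;\V_\mu)$\\
$\LG_m$, $\Gr_d$ & Lagrangian Grassmannian of $\C^{2m}$, Grassmannian of $d$-planes in $\C^{2d}$\\
$S[12]$ & $p$-adic Galois representation of the cusp form $\Delta$ of weight $12$\\
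$B_i$ & Bernoulli number
\end{tabular}
\smallskip

By \cite{vdG}, the Chern classes $\lambda_i$ of the Hodge bundle generate a subring $R_g\cong H^\pu(\LG_g)$ of $H^\pu(\ATOR g)$, with
\begin{equation}\label{taut}
\lambda_k^2=2\sum_{i\ge1}(-1)^{i-1}\lambda_{k+i}\lambda_{k-i},\qquad
\int\lambda_1\cdots\lambda_g=\prod_{i=1}^g\frac{|B_{2i}|}{4i}.
\end{equation}
The square-free monomials form a basis of the unimodular lattice $H^\pu(\LG_g;\Z)$. The image of $R_g$ in $H^\pu(\ab g)$ is $R_g/(\lambda_g)$, and its elements are called \emph{tautological}.

The Leray spectral sequence of $\pi\colon\cX_h^s\to\ab h$ is split by algebraic correspondences \cite{DM}. By Weyl's invariant theory, all morphisms between the local systems $R^i\pi_*\Q$, for varying $i$ and $s$, are induced by algebraic correspondences as well. We can therefore call a class in $W^k(h,\mu)$ \emph{algebraic} if it is algebraic on $\cX_h^s$ for one, and hence every, embedding of a twist of $\V_\mu$ in some $R^i\pi_*\Q$. We extend scalars to $\C$ or $\Q_p$ when needed.

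\section{Main theorems}\label{s:main}

\begin{thm}\label{mainthm}
The cohomology of $\ATOR g$ vanishes in odd degree and is algebraic in every even degree if and only if $g\le6$.
\end{thm}

\begin{thm}\label{genus7}
The odd cohomology of $\ATOR7$ vanishes. There is an orthogonal decomposition $H^\pu(\ATOR7;\Q)=A\oplus T$, where $A$ is the span of the algebraic classes and every composition factor of the Galois representation $T\otimes\Q_p$ is a Tate twist of $\Sym^2S[12]$. In particular, $\ATOR7$ satisfies the Tate conjecture over every number field, and homological and numerical equivalence agree on it.
\end{thm}

\begin{thm}\label{lowdegree}
For every $g$ and every even $k\le20$, the group $H^k(\ATOR g;\Q)$ is algebraic. This fails for $(g,k)=(7,22)$.
\end{thm}

\begin{cor}\label{singular}
Let $Y$ be any toroidal compactification of $\ab g$ with $g\le6$, for instance the second Voronoi or the perfect cone compactification. Then $W_{-k}H_k(Y;\Q)$ is spanned by algebraic cycles for all $k$. In particular $H^{10}(\AVOR4;\Q)$ is algebraic.
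\end{cor}

\begin{proof}[Proof of Theorems~\ref{mainthm} and~\ref{lowdegree}]
A stratum of $\ATOR g$ of torus rank $g-h$ is a finite quotient of a torus bundle over $\cX_h^{g-h}$, and this description holds over $\Q$, see \cite{FC}. A torus bundle is open in a vector bundle, so its pure cohomology is a quotient of that of the base. Gysin sequences are right exact on pure cohomology, and algebraic classes on a stratum extend by taking closures. This proves the following.
\begin{itemize}
\item[$(*)$] The quotient of $H^k(\ATOR g)$ by the algebraic classes has a filtration whose graded pieces are quotients of Tate twists of $W^j(h,\mu)/(\text{algebraic classes})$, where $h+\mu_1\le g$, $j\le k$ and $j\equiv k \bmod 2$.
\end{itemize}
Suppose that $g\le7$, or that $k\le20$ is even. By Theorem~\ref{list}, the groups $W^j(h,\mu)$ which occur are spanned by tautological classes and by certain spaces $N_{1,m}$ and $N_{2,m}$, all of even weight. The spaces $N_{2,m}$ occur only for $g\ge7$. Now $N_{1,m}$ is algebraic by Proposition~\ref{first}, and $N_{2,m}$ is algebraic in weight $\le20$ by Proposition~\ref{second}. This proves the positive statements.

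For $g\ge7$ the cohomology of $\ATOR g$ is not of Tate type, and $H^{22,0}(\ATOR7)\ne0$, by \cite[Theorems 1.9 and 1.12]{CPT}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{genus7}]
We have just seen that the odd cohomology vanishes. By $(*)$ and Propositions~\ref{first} and~\ref{second}, all composition factors of $H^\pu/A$ are twists of $\Sym^2S[12]$. The same is then true for $T=A^\perp$, which is dual to $H^\pu/A$. The representation $\Sym^2S[12]$ remains irreducible on open subgroups, because $S[12]$ has open image. Hence $A\cap T=0$, and $T$ contains no Tate classes.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{singular}]
The group $W_{-k}H_k(Y)$ is the image of the homology of a toroidal resolution of $Y$.
\end{proof}

\section{Torus rank $0$}\label{s:0}

\subsection{Description of the pure cohomology}
Let $f$ be the cuspidal eigenform of level one and weight $w+1\in\{12,16,18,20,22\}$. We normalize $L(s,f)$ to have centre $\frac12$. Its only vanishing critical value is $L(\frac12,f)$ for $w=17,21$. We call $(f,d,m)$ \emph{admissible} if
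\begin{itemize}
\item $d=1$, or $d=2$ and $f=\Delta$;
\item $m\ge0$, and $a:=\frac{w-1}2-d-m\ge0$;
\item $m\ge1$ in case $w=17,21$.
\end{itemize}
We then put $h=2d+m$, $\mu=(a^{2d},0^m)$ and $\V=\V_\mu$. Note that $h+\mu_1=\frac{w-1}2+d$. For the largest possible $m$ the local system $\V$ is trivial.

The group $W^\pu(h,\mu)$ is the image of the intersection cohomology of the Satake compactification. By the theorem of Looijenga and Saper--Stern, it is also the image of the $L^2$-cohomology, and this is compatible with Hodge types \cite{HZ}. Let $N_{d,m}\subset W^\pu(h,\mu)$ be the image of the summand with Arthur parameter $f[2d]\oplus[2m+1]$. The following result is contained in \cite{Ta} and in \cite[\S2]{CPT}, see in particular Proposition~2.3 there and its tables. It rests on \cite{Ar,AMR,CL}.

\begin{thm}\label{list}
Suppose that $h+\mu_1\le7$, or that $k\le20$ is even. Then $W^k(h,\mu)$ is the direct sum of the tautological classes (if $\mu=0$) and the weight $k$ part of $N_{d,m}$ (if $(h,\mu)$ comes from an admissible triple).

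The discrete spectrum of level one with parameter $f[2d]\oplus[2m+1]$ contains exactly once the cohomological representation $J_{d,m}$ with Levi subgroup $U(d,d)\times\Sp(2m,\R)$. For $d=1$ it contains nothing else. For $d=2$ the remaining constituents are $J^\pm$, with Levi subgroups $U(4,0)\times\Sp(2m,\R)$ and $U(0,4)\times\Sp(2m,\R)$, each occurring once. In this case $\Sym^2S[12]$ occurs in weight $22$ in the intersection cohomology.
\end{thm}

We recall the cohomology of $J=J_{d,m}$ from \cite{VZ}. Let $K=U(h)$ and let $\fr g=\fr k\oplus\fr s$ be the complexified Cartan decomposition. Let $H\in\fr k$ have eigenvalues $(1^d,0^m,(-1)^d)$ on $\C^h$. Let $\fr l$ be its centralizer in $\fr g$ and $\fr u$ the sum of its positive eigenspaces. Choose a generator $e$ of $\bigwedge^{\rm top}(\fr u\cap\fr s)$, and a generator $v$ of the line of largest $H$-weight in $\V^\vee$.

The module $J$ has a $K$-type $\tau$ of multiplicity one whose largest $H$-weight is $d(w+1)$, attained on a line $\C v_\tau$. In all other $K$-types the largest $H$-weight is bigger. The complex computing $I_{d,m}:=H^\pu(\fr g,K;J\otimes\V)$ has zero differential, and the formula
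\begin{equation}\label{VZ}
\omega(e\wedge\eta\otimes v)=c(\eta)\,v_\tau,\qquad \eta\in\textstyle\bigwedge^\pu(\fr l\cap\fr s),
\end{equation}
defines an isomorphism $\omega\mapsto c$ of $I_{d,m}$ with $H^\pu(\Gr_d\times\LG_m)$. We write $I^i_{d,m}$ for the part corresponding to $H^{2i}$. It has weight $d(w-d)+2i$ and Hodge type $(q,q)$. Thus the lowest weight is $w-1$ for $d=1$ and $18$ for $d=2$.

It follows from \eqref{VZ} that an invariant form acts through its restriction to $\fr l\cap\fr s$. In particular the induced map $R_h\to H^\pu(\LG_m)$ is onto. Moreover $\lambda_1$ acts as $x+y$, where $x$ generates $H^2(\Gr_d)$ and $y$ is the class $\lambda_1$ of $\LG_m$. In the same way, the cohomology of each of $J^\pm$ is generated over $R_h$ by one class, of type $(22,0)$ or $(0,22)$.

\subsection{Residues of Eisenstein series}
Let $D$ be the discrete series representation of $\GL(2,\R)$ generated by $f$, and let $J_{0,m}$ be the trivial representation. Put $s_0=d-\frac12$.

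\begin{lem}\label{residue}
Let $(f,d,m)$ be admissible. The Eisenstein series $E(s)$ on $Y_s=\Ind(D|\det|^s\otimes J_{d-1,m})$ has a simple pole at $s_0$, and the image of its residue is $J_{d,m}$. Up to a twist by a power of $|\det|$, the constant term of $J_{d,m}$ along the parabolic subgroup with Levi factor $M$ has the component $J_M$ in the following cases:
\begin{itemize}
\item[(a)] $M=\GL(r)\times\Sp(2h-2r)$ and $J_M=1\otimes J_{d,m-r}$, if $(f,d,m-r)$ is admissible;
\item[(b)] $M=\GL(2)\times\Sp(2h-4)$ and $J_M=D\otimes J_{d-1,m}$.
\end{itemize}
The other components have different infinitesimal characters.
\end{lem}

\begin{proof}
We use the standard theory of \cite{MW2}: poles, vanishing and square integrability are detected by the cuspidal constant terms. We record such a term as a word in letters $[z]$ for $f|\det|^z$ and $j$ for $|\cdot|^j$. The trivial representation has the single word $(-m,\dots,-1)$. The terms of $E(s)$ arise from those of $J_{d-1,m}$ by putting $[s]$ in front and moving it to the right. At the end of the word it may be changed to $[-s]$ and moved back to the left. Each move contributes a quotient of $L$-functions and an archimedean intertwining operator.

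At $s_0$, a move past a letter $j$ involves the representation $D|\det|^z\times1$ of $\GL(3,\R)$ with $|z|\le s_0+m<w/2$. This representation is irreducible \cite{SV}. The composite of the intertwining operators in the two directions is a non-zero multiple of $(w^2/4-z^2)^{-1}$, and one of them converges. So both are holomorphic isomorphisms. All other archimedean operators are in their range of convergence. Poles can thus only come from the $L$-functions.

Let $d=1$. The terms containing $[s]$ are holomorphic at $\frac12$. If $[-s]$ has been moved back by $i$ places, the coefficient is
$$
\frac{L(s-i,f)\,\zeta(2s)}{L(s+m+1,f)\,\zeta(2s+1)}.
$$
This has a simple pole at $\frac12$, unless $i=0$ and $L(\frac12,f)=0$. Let $d=2$. Then all factors are finite and non-zero at $\frac32$, except for the factor $L(s-\frac12,\Delta\times\Delta)/L(s+\frac12,\Delta\times\Delta)$, which has a simple pole. It appears when $[-s]$ passes $[-\frac12]$.

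Hence the terms of the residue are the shuffles of $([-s_0],\dots,[-\frac12])$ with $(-m,\dots,-1)$, where the shuffle ending in $[-\frac12]$ is omitted if $L(\frac12,f)=0$. All exponents are negative, so the residue is square integrable. Up to the isomorphisms above, $Y_{s_0}$ is a quotient of a standard module, and each term of the residue is a non-zero multiple of the long intertwining operator. The image of the residue is therefore the Langlands quotient, which is $J_{d,m}$ by \cite[Theorem 6.16]{VZ}.

For (a) and (b), take the shuffles beginning with $(-m,\dots,-m+r-1)$ and with $[-s_0]$ respectively. They form a non-zero component, singled out by its infinitesimal character. It is square integrable modulo the centre, hence semisimple. One of its cuspidal constant terms embeds it in the dual of a standard module, whose only irreducible submodule is $J_M$.
\end{proof}

\subsection{Restriction to the boundary}
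Let $P=MN$ be as in (a) or (b). We may assume that $H\in\fr k\cap\fr m$. In case (a) it lies in the symplectic factor, and in case (b) its component in $\fr{gl}_2$ has eigenvalues $\pm1$. Let $e_N$ generate $\bigwedge^{\rm top}(\fr u\cap\fr n)$. The vector $e_N\otimes v$ has the largest $H$-weight in $\bigwedge^\pu\fr n\otimes\V^\vee$, and the smallest degree for this weight. Hence it is a cycle for the homology of $\fr n$, and it generates an irreducible $M$-module $\V_M^\vee$.

Adding up the weights of $\fr u\cap\fr n$ identifies $\V_M$ up to a power of the determinant. In case (a) it is the local system attached to $(f,d,m-r)$. In case (b) it is the product of $\Sym^{w-1}$ with the local system attached to $(f,d-1,m)$, which is trivial if $d=1$. Taking the constant term of a differential form along $N$ and contracting with $\V_M^\vee$ gives maps
\begin{align*}
\rho_r&\colon H^\pu(\ab h;\V)\to H^\pu(\ab{h-r};\V_M)&&\text{in case (a)},\\
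\rho'&\colon H^\pu(\ab h;\V)\to H^\pu(\GL(2,\Z)\times\Sp(2h-4,\Z);\V_M)&&\text{in case (b)}.
\end{align*}
They factor through the restriction to the Borel--Serre face of $P$.

\begin{lem}\label{restriction}
Let $\ev\colon J\to J_M$ be a non-zero homomorphism of $(\fr p,K\cap M)$-modules, with $\fr n$ acting trivially on $J_M$. Composition with $\ev$ and contraction with $\V_M^\vee$ induce a non-zero multiple of the restriction from $\Gr_d\times\LG_m$ to $\Gr_d\times\LG_{m-r}$ in case (a), and to $\Gr_{d-1}\times\LG_m$ in case (b). In case (b) the result is tensored with the class of $f$ in degree $1$. In particular, this describes $\rho_r$ and $\rho'$ on the image of $I_{d,m}$.
\end{lem}

\begin{proof}
The map $\ev$ corresponds to an embedding of $J$ in an induced module, so $\ev(\tau)\ne0$. Every $(K\cap M)$-type of $J_M$ has largest $H$-weight at least $d(w+1)$, with equality only for the minimal one. So $\ev(\tau)$ is this minimal type, and $\ev(v_\tau)$ spans its line of largest weight. Under $\fr g/\fr k=\fr p/(\fr k\cap\fr m)$ we have $e=e_N\wedge e_M$, where $e_M$ is the analogue of $e$ for $M$. The claim now follows by applying $\ev$ to \eqref{VZ}. The last statement follows from Lemma~\ref{residue}, since components with other infinitesimal characters do not contribute to the cohomology of $\V_M$.
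\end{proof}

\begin{prop}\label{generation}
\begin{itemize}
\item[(i)] The $R_h$-module $N_{1,m}$ is generated in weight $w-1$, and $N_{2,m}$ is generated in weights $\le22$.
\item[(ii)] If $\V$ is trivial, then $\rho_r$ sends algebraic classes to algebraic classes. It maps the image of $I^i_{d,m}$ onto the image of $I^i_{d,m-r}$.
\end{itemize}
\end{prop}

\begin{proof}
(i) Let $P$ be as in (b) and let $t$ be the function $\log|\det|$ on the $\GL(2)$-factor. A cocycle $\omega$ for $Y_{s_0}\otimes\V$ extends to the family $\omega_s=e^{(s-s_0)t}\omega$, and $\mathrm d\omega_s=(s-s_0)\,\mathrm dt\wedge\omega_s$. Apply $E(s)$ and take the constant Laurent coefficient at $s_0$. This shows that the residue of $E(s)(\mathrm dt\wedge\omega_s)$ is an exact form. Thus the kernel $\mathcal K$ of $I_{d,m}\to N_{d,m}$ contains the image of $\mathrm dt\wedge H^\pu(\fr g,K;Y_{s_0}\otimes\V)$.

Now use Poincar\'e duality for $(\fr g,K)$-cohomology and the embedding $J\cong J^\vee\subset Y_{s_0}^\vee$. The image of $\mathcal K^\perp$ in the cohomology of $Y_{s_0}^\vee\otimes\V$ is killed by $\mathrm dt$. This cohomology is free over the exterior algebra on $\mathrm dt$ by \cite[III.3.3]{BW}, so the image is divisible by $\mathrm dt$. By Lemma~\ref{restriction}, the elements of $\mathcal K^\perp$ restrict to zero on $\Gr_{d-1}\times\LG_m$.

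Let $R_h^+$ be the augmentation ideal. The dual of $I_{d,m}/(\mathcal K+R_h^+I_{d,m})$ thus consists of classes which are killed by $R_h^+$ and restrict to zero. For the intersection pairing of $\Gr_d\times\LG_m$, such classes are orthogonal to $R_h^+H^\pu$ and to the Gysin image of $\Gr_{d-1}\times\LG_m$. These two subspaces together contain $H^{2i}$ for all $i\ge2d-1$. Indeed, $H^\pu$ is generated over $R_h$ by $H^\pu(\Gr_d)$, and the Gysin image contains $H^{2i}(\Gr_d)$ for $i\ge2d-1$. Hence $I_{d,m}/\mathcal K$ is generated in degrees $i\le2d-2$. Together with the description of the cohomology of $J^\pm$, this proves (i).

(ii) Extend an algebraic class to $\ATOR h$ and pull it back to the cover $\cX_{h-r}^r$ of the stratum of a maximal cone of torus rank $r$. The punctured neighbourhood of this cover is homotopy equivalent to a torus bundle with fundamental group $\Sp(2h-2r,\Z)\ltimes N(\Z)$. So the restriction of our class to this group is the pull-back of an algebraic class on $\cX^r_{h-r}$. Its image under $\rho_r$ is obtained from the latter by a morphism of local systems $R^{2dr}\pi_*\C\to\V_M$, and is therefore algebraic. Surjectivity follows from Lemma~\ref{restriction}.
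\end{proof}

\section{Torus rank $1$}\label{s:1}

\subsection{A congruence}
We consider the following genera and primes:
$$
\begin{array}{c|cccccc}
g&6&7&8&9&10&11\\\hline
\ell&691&691&3617&43867&283&593
\end{array}
$$
In each case $\ell$ divides $B_2B_4\cdots B_{2g}$ exactly once, $\ell>g^2$, and $\ell$ does not divide the order of $G=\Sp(2g,\Z/4)$. Put $\cO=\Z_{(\ell)}$. Let $X$ be a smooth projective $G$-equivariant toroidal compactification of the level cover $\ab g(4)$, with simple normal crossing boundary. We call a class \emph{integral} if it is an $\cO$-linear combination of classes of subvarieties. Let $t\colon H^\pu(X)\to R_g$ be the orthogonal projection.

\begin{lem}\label{congruence}
Assume that $k=g-1$, or that $g=7$ and $k\le11$. Let $Z\in H^{2k}(X)$ and $Z'\in H^\pu(X)$ be integral and $G$-invariant. If the restriction of $Z$ to $\ab g(4)$ is tautological, then
$$\int_X\lambda_{g-1}\,t(Z)\,Z'\in\cO.$$
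\end{lem}

\begin{proof}
On the closure of a stratum of torus rank $r$ the Hodge bundle has a trivial quotient of rank $r$. So $\lambda_g$ vanishes on each boundary divisor, and $\lambda_{g-1}$ vanishes on each closed stratum of torus rank $\ge2$.

Put $b=Z-t(Z)$. It suffices to show that $\int\lambda_{g-1}bZ'\in\cO$. By assumption, $b$ differs from some $\gamma\in R_g$ by a class supported on the boundary. Then $\gamma$ is orthogonal to $\lambda_gR_g$, so it lies in $\lambda_gR_g$ and vanishes on $\ab g(4)$. Hence $b$ is a sum of Gysin images of classes on the boundary divisors, and we may choose this collection to be $G$-invariant. Only the divisors of torus rank $1$ contribute to $\lambda_{g-1}b$, and $G$ permutes them transitively.

Let $B$ be one of them and put $h=g-1$. Its open stratum is the universal family $\pi\colon B^0\to\ab h(4)$. The normal bundle of $B^0$ has class $\epsilon\theta$, where $\theta$ is the symmetric theta class, trivial along the zero section, and $-\epsilon$ is a power of $2$. The number $\la u\ra=\int_B\lambda_hu$ depends only on the restriction of $u$ to $B^0$. By the projection formula it even depends only on $\pi_*(u|_{B^0})$. It lies in $\cO$ if $u|_{B^0}$ is integral. Let $c$ be the restriction to $B^0$ of the class chosen on $B$, and let $z$ be that of $Z'$. We have to show that $\la cz\ra\in\cO$.

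Consider the relative Lefschetz decomposition
$$
H^\pu(B^0)=\bigoplus_{i+j\le h}\theta^i\,H^\pu(\ab h(4);\V_{1^j}),
$$
and let $\Pi$ be the projection onto the summands with $i>0$. Up to sign, the dual Lefschetz operator $\Lambda$ is the Pontryagin product with $\theta^{h-1}/(h-1)!$, see \cite{Ku}. So it preserves integral classes. The eigenvalues of $\theta\Lambda$ are the integers $i(h-j-i+1)<\ell$. Hence $\Pi$ is a polynomial in $\theta\Lambda$ over $\cO$ without constant term. It follows that $\Pi z=\theta z_1$ with $z_1$ integral. Since $Z|_{B^0}=t(Z)+\epsilon\theta c$, the class $\epsilon\theta c=\Pi(Z|_{B^0})$ is integral as well. Therefore $\la c\,\Pi z\ra\in\cO$.

The remaining term $\la c\,(z-\Pi z)\ra$ involves only the components $\theta^{h-j}c_j$ of $c$. By invariance we have $c_j\in W^{2(k-g+j)}(h,1^j)$, and the weight is at most $20$. We claim that all $c_j$ vanish. For $j>0$, Theorem~\ref{list} leaves two possibilities. Either $j=2$, $2h+1=w$ and the weight is at least $w-1$; or $j=4$, $h=6$ and the weight is at least $18$. Both are excluded by the assumption on $k$, as $w\neq13$. The class $c_0$ has weight at most $8$, so it is tautological. As $b$ is orthogonal to $R_g$, we have $\la\theta^hc_0\gamma\ra=\la c\gamma\ra=0$ for all $\gamma\in R_g$. So $c_0$ is divisible by $\lambda_h$ and vanishes on $\ab h$.
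\end{proof}

\begin{prop}\label{first}
For every admissible $(f,1,m)$, the space $N_{1,m}$ is algebraic.
\end{prop}

\begin{proof}
By Proposition~\ref{generation} we need only consider the line $I^0_{1,m}$ for the largest $m$. By Theorem~\ref{list} it is then enough to find a non-tautological algebraic class in $H^{2g-2}(\ab g)$, where $2g=w+1$. Let $Z$ be the closure in $X$ of the preimage of $\ab1\times\ab{g-1}$. Its tautological projection is $\frac g{6|B_{2g}|}\lambda_{g-1}$ by \cite{CMOP}, which is a unit times $\lambda_{g-1}/\ell$. Take $Z'=\lambda_1\cdots\lambda_{g-3}Z$. Since $\lambda_{g-1}^3=2\lambda_g\lambda_{g-1}\lambda_{g-2}$, the integral in Lemma~\ref{congruence} has $\ell$-adic valuation $-1$. So $Z$ is not tautological on the open part.
\end{proof}

\subsection{The Prym cycle}
From now on $g=7$ and $\ell=691$. We abbreviate $\lambda_{54}=\lambda_5\lambda_4$ and so on. Let $\Rb$ be the stack of admissible double covers of genus $6$ curves with four ordered branch points. It has dimension $19$, and the Prym varieties have dimension $7$ and a polarization of type $(1,2,\dots,2)$.

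Over the locus of smooth covers, choose a maximal isotropic subgroup in the kernel of the polarization and a level $4$ structure on the quotient. This defines a cover of degree $|G|\prod_{i=1}^6(2^i+1)$, which is prime to $\ell$, together with a map to $\ab7(4)$. We resolve the induced rational map to $X$ and push forward the fundamental class. This gives an integral $G$-invariant class $Z_{\rm Pr}\in H^{18}(X)$. Semi-abelian extensions are unique and isogenies preserve Hodge bundles. Hence for $\gamma\in R_7$ the number $\int_XZ_{\rm Pr}\gamma$ equals, up to a fixed unit, the integral of $\gamma$ over $\Rb$ formed with the Prym Hodge bundle.

\begin{lem}\label{prym}
The class $\ell\,t(Z_{\rm Pr})$ has coefficients in $\cO$. Modulo $\ell$ it is a non-zero multiple of $\sigma=\lambda_{54}-2\lambda_{63}+2\lambda_{72}$.
\end{lem}

\begin{proof}
The first claim follows from \eqref{taut} and unimodularity. By Proposition~\ref{integrals} the reduction is non-zero and is killed by $q=11!\ch_{11}=3\lambda_{74}-\lambda_{65}$. On the basis of degree $9$, the relations \eqref{taut} give
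\begin{align*}
q\lambda_{72}&=-\lambda_{7652},& q\lambda_{621}&=-\lambda_{76421},\\
q\lambda_{63}&=-\lambda_{7643},& q\lambda_{531}&=-\lambda_{75431}+4\lambda_{76421}-8\lambda_{7652},\\
q\lambda_{54}&=2\lambda_{7652}-2\lambda_{7643},& q\lambda_{432}&\equiv-\lambda_{65432}\bmod\lambda_7.
\end{align*}
So the kernel of $q$ modulo $\ell$ is spanned by $\sigma$.
\end{proof}

Let $a_i$ and $b_i$ be the Hodge classes of the two factors of $\ab2\times\ab5$. For a polynomial $\xi$ in these classes with coefficients in $\cO$, let $Z(\xi)$ be the $G$-average of its push-forward to $X$ from a suitable compactification of $\ab2(4)\times\ab5(4)$. This class is integral, of codimension $10+\deg\xi$.

\begin{lem}\label{nontaut}
The following classes are not tautological on $\ab7$: the class $Z_{\rm Pr}$, the class $Z(1)$, and $Z(\beta a_1+\beta'b_1)$ for $\beta\in\cO$ and $\beta'\in\cO^\times$.
\end{lem}

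\begin{proof}
We have $\lambda_6\sigma=\lambda_{654}-4\lambda_{753}+2\lambda_{762}$. In $R_2\otimes R_5$ these three monomials become $6$, $1$ and $0$ times $a_1a_2b_3b_4b_5$. So $\lambda_6\sigma$ restricts to $2a_1a_2b_3b_4b_5$. By Lemma~\ref{prym}, both
$$
\int_X\lambda_6\lambda_2\lambda_1\,t(Z_{\rm Pr})\,Z(1)\quad\text{and}\quad
\int_X\lambda_6\lambda_2\,t(Z_{\rm Pr})\,Z(\beta a_1+\beta'b_1)
$$
have valuation $-1$. The projection $t$ is $R_7$-linear and self-adjoint, so Lemma~\ref{congruence} applies to either factor.
\end{proof}

\section{Torus rank $2$ and $3$}\label{s:23}

It remains to show that the cycles of Lemma~\ref{nontaut} are sufficiently independent. We use the maps $\rho'$ and $\rho_3$ for the triple $(\Delta,2,3)$, where $h=7$ and $\V$ is trivial.

\begin{lem}\label{faces}
The maps $\rho'$ and $\rho_3$ kill all tautological classes. Moreover $\rho'Z(\xi)=0$ for all $\xi$, and $\rho_3Z(a_1)=\rho_3Z(b_1)$.
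\end{lem}

\begin{proof}
Let $P$ be the stabilizer of an isotropic sublattice $U$ of rank $r=2$ or $3$. The central element of the factor $\GL(U)$ of $M$ which acts by $2$ on $U$ induces a finite covering $\phi$ of the Borel--Serre face of $P$ onto itself. On $\fr n=(U\otimes U^\perp/U)\oplus\Sym^2U$ it acts by $2$ and $4$. Counting the weights of $\fr u\cap\fr n$ gives $\rho'\phi^*=2^{10}\rho'$ and $\rho_3\phi^*=2^{12}\rho_3$. Tautological classes are fixed by $\phi^*$, and so they are killed.

Close to any compact part of the face, $U$ is spanned by the short vectors of the period lattice. If the abelian variety is a product $A_2\times A_5$, then $U$ is therefore stable under $(-1,1)$ and splits into parts of ranks $r_1$ and $r_2$. So the restriction of $Z(\xi)$ is a sum of Gysin images of $\xi$ from the corresponding faces for $\Sp(4)\times\Sp(10)$. The map $\phi$ restricts to a covering of each of these faces and fixes $\xi$. Comparing the degrees of the two coverings, we see that each Gysin image is an eigenvector of $\phi^*$. Its eigenvalue is the determinant of $\phi$ on the normal directions in $\fr n$, namely $2^\nu$ with
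$$\nu=r_1(10-2r_2)+r_2(4-2r_1)+2r_1r_2.$$

For $r=2$ we get $\nu\in\{8,12,20\}$, hence $\rho'Z(\xi)=0$. For $r=3$ we get $\nu\in\{12,14,20\}$, and only $(r_1,r_2)=(0,3)$ contributes. In that case $U^\perp/U=V_1\oplus V_2$, with symplectic forms $\theta_i$ on the spaces $V_i$ of dimension $4$, and the normal directions in $\fr n$ are $U\otimes V_1$. So $\rho_3Z(\xi)$ is the Gysin image of $\xi\otimes u$ under $\ab2\times\ab2\to\ab4$, where $u$ is the component in $\V_{3,3,3,3}$ of a volume form of $U\otimes V_1$.

The dual of $\V_{3,3,3,3}$ is spanned by the lines $\bigwedge^{12}(U\otimes L)$ with $L$ Lagrangian. On such a line $u$ is given by $(\theta_1^2|_L)^{\otimes3}$. Since $\theta_1|_L=-\theta_2|_L$, the section $u$ is invariant under the exchange of the two factors $\ab2$. This exchange takes $a_1$ to $b_1$.
\end{proof}

\begin{lem}\label{middle}
The map $I^2_{2,0}\to H^{10}(\ab4;\V_{3,3,3,3})$ is injective.
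\end{lem}

\begin{proof}
By \cite[Theorem 18]{Fr} and \cite{FS}, the automorphic forms with cuspidal support $([\frac32],[\frac12])$ compute a direct summand of this cohomology. By \cite[Theorem 14]{Fr}, their quotient by the square integrable forms is filtered by modules induced from the discrete spectrum of proper Levi subgroups, with positive exponent. Such a module has the cohomology of the inducing representation, shifted by the length of the relevant Kostant representative.

There are three of these modules. Indeed, on $\GL(4)$ only a twist of the Speh representation occurs \cite{MW1}, and on $\Sp(4)$ the Eisenstein series of $\Delta$ has no pole at $\frac32$. The Kostant representatives are given by the following rearrangements of $(7,6,5,4)$:
$$
\begin{array}{l|c|c|c}
\text{Levi subgroup}&\text{weight}&\text{length}&\text{semisimple rank}\\\hline
\GL(4)&(5,4,-6,-7)&7&3\\
\GL(2)\times\Sp(4)&(4,-7;6,5)&8&3\\
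\GL(2)\times\GL(2)&(4,-7;5,-6)&10&2
\end{array}
$$
The inducing representations are unitary up to twist and infinite-dimensional on each simple factor. So they have no cohomology below the rank \cite[V.3]{BW}. The quotient therefore has no cohomology in degree $9$, and the claim follows.
\end{proof}

\begin{prop}\label{second}
For $0\le m\le3$ the space $N_{2,m}$ is algebraic in weight $\le20$. Its quotient by the algebraic classes is a quotient of $\Sym^2S[12]\otimes R_h$.
\end{prop}

\begin{proof}
We begin with $m=3$ and identify $N_{2,3}$ with the quotient of $W^\pu(7,0)$ by the tautological classes. By Lemma~\ref{nontaut}, the image $\alpha$ of $Z_{\rm Pr}$ spans the part of weight $18$. We write $c\alpha$ for the image of $c\in H^\pu(\Gr_2\times\LG_3)$. Let $\rho''$ be the result of applying $\rho'$ first on $\ab7$ and then on $\ab5$. By Lemma~\ref{restriction}, it sends $x$ to $0$ and $y$ to $\lambda_1\in H^2(\ab3)$, up to a non-zero tensor factor. Recall that $\lambda_1^2\ne0$ on $\ab3$.

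By Lemma~\ref{faces} we have $\rho''Z(1)=0$. So $Z(1)=\kappa x\alpha$ for a scalar $\kappa$, and $\kappa\ne0$ by Lemma~\ref{nontaut}. Together with $\lambda_1\alpha=(x+y)\alpha$, this class spans the part of weight $20$.

We claim that $\lambda_1^2\alpha$, $Z(a_1)$ and $Z(b_1)$ are linearly independent. Applying $\rho''$ shows that a relation cannot involve $\lambda_1^2\alpha$. So it can be written as $Z(\beta a_1+\beta'b_1)=0$, with $\beta,\beta'\in\cO$ not both divisible by $\ell$. By Lemma~\ref{nontaut} we have $\ell\mid\beta'$, hence $\beta+\beta'\ne0$. By Lemmas~\ref{faces} and~\ref{restriction}, the class
$$
\rho_3Z(\beta a_1+\beta'b_1)=\tfrac12(\beta+\beta')\,\rho_3\bigl(\lambda_1Z(1)\bigr)
$$
is a non-zero multiple of the image of $x^2\in I^2_{2,0}$. It does not vanish by Lemma~\ref{middle}, which proves the claim.

These three classes have type $(11,11)$, so they come from the four-dimensional space $I^2_{2,3}$. Now let $m$ be arbitrary. By Proposition~\ref{generation}(ii), the space $N_{2,m}$ is algebraic in weight $\le20$, and the elements of $I^2_{2,m}$ with algebraic image form a subspace of codimension at most $1$. Taking $J^\pm$ into account, the quotient of $N_{2,m}$ by the algebraic classes has dimension at most $3$ in weight $22$.

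The kernel of the map from intersection cohomology to $W^{22}(h,\mu)$ comes from the boundary divisors of a smooth compactification of $\cX_h^a$. Its Hodge--Tate weights therefore lie between $1$ and $21$. So the constituent $\Sym^2S[12]$ of Theorem~\ref{list} survives in $N_{2,m}$. It is not algebraic, and hence it is the whole quotient in weight $22$. We conclude by Proposition~\ref{generation}(i).
\end{proof}

\appendix
\section{Hodge integrals on spaces of double covers}

Consider the stack of admissible double covers of genus $k$ curves with $n$ branch points and $r$ further markings. It has degree $2^{2k-1}$ over $\Mb_{k,n+r}$. For $n>0$ the Prym Hodge bundle has rank $g=k-1+n/2$. We write $\la\cdots\ra_k$ for integrals over this stack. The symbols $\upsilon_b$ and $\tau_a$ stand for powers of $\psi$-classes, pulled back from $\Mb_{k,n+r}$, at a branch point and at another marking respectively.

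For odd $m$, Chiodo's formula \cite{Ch} gives $\ch_m=\frac{B_{m+1}}{(m+1)!}P_m$, where $P_m$ is a combination of $\kappa$-, $\psi$- and boundary classes with coefficients in $\Z[\frac12]$. Put $c_\tau=1$ and $c_\upsilon=2^{-m}-1$. For a product $\Xi$ of insertions the formula reads
\begin{multline}\label{chiodo}
\la P_m\Xi\ra_k=\la\tau_{m+1}\Xi\ra_k-\sum_{x_a\in\Xi}c_x\la x_{a+m}\,\Xi/x_a\ra_k\\
+\sum_{i+j=m-1}\ \sum_{x=\tau,\upsilon}(-1)^ic_x\Bigl(\la x_ix_j\Xi\ra_{k-1}+\sum\la x_i\Xi_1\ra_{k_1}\la x_j\Xi_2\ra_{k_2}\Bigr),
\end{multline}
where the last sum runs over the ordered splittings of $\Xi$ and $k$. Put $D_b=1/(2b+1)!!$.

The next formula is the orbifold counterpart of Maulik's formula for the resolved $A_1$-singularity \cite{Ma}; see \cite{Zh,Hu} for this correspondence. We give a direct proof. Its first step follows Zhou \cite{Zh}, and the identities established afterwards are of the kind proved by Liu and Xu \cite{LX}.

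\begin{prop}\label{psi}
Let $n\ge4$, $a_i\ge2$ and $\sum(a_i-1)+\sum b_j=k$. Then
$$
\Bigl\la\lambda_g\lambda_{g-1}\prod_{i=1}^r\tau_{a_i}\prod_{j=1}^n\upsilon_{b_j}\Bigr\ra_k
=\frac{(2^{2g}-1)|B_{2g}|}{2g\cdot4^k}\cdot\frac{(2g-1+r)!}{(2g-1)!}\prod_iD_{a_i-1}\prod_jD_{b_j}.
$$
\end{prop}

\begin{proof}
Put $m=2g-1=2k+n-3$, so that $\lambda_g\lambda_{g-1}=\frac{|B_{2g}|}{2g}P_m$. Let $\mathcal F(t_0,t_1,\dots)$ be the Witten--Kontsevich potential. We write $\partial_a=\partial/\partial t_a$, use a prime for $\partial_0$, and set
$$
F(y;t)=y^{-2}+\sum_{a\ge0}(-1)^at_ay^{-a-1}+\sum_{a\ge0}y^a\partial_a\mathcal F.
$$
Let $\Sigma_\pm$ be the coefficient of $y^{m-1}$ in $\prod\partial_{t_{a_i}}\prod\partial_{s_{b_j}}\bigl(F(y;t+s)F(-y;t\pm s)\bigr)$ at $s=t=0$. Let $\Sigma_0$ be the sum $\sum(-1)^i\la\tau_i\tau_j\Xi\ra$ formed on $\Mb_{k-1,n+r+2}$. The first two terms of $F$ account for the first line of \eqref{chiodo}, which becomes
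$$
\la P_m\Xi\ra_k=2^{2k-3}\bigl((1+c_\upsilon)(\Sigma_++\Sigma_0)+(1-c_\upsilon)\Sigma_-\bigr).
$$
By Mumford's formula, $\Sigma_++\Sigma_0$ is a multiple of an integral of $\ch_m$ of the usual Hodge bundle in genus $k$. It vanishes because $m>2k-1$. As $2^{m}(1-c_\upsilon)=2^{2g}-1$, it remains to prove that
\begin{equation}\label{goal}
\Sigma_-=2^n4^{-k}\frac{(m+r)!}{m!}\prod D_{a_i-1}\prod D_{b_j}.
\end{equation}

Put $\delta=\sum t_{a+1}\partial_a$ and $u=\mathcal F''$. The string and KdV equations \cite{Ko} say that
\begin{equation}\label{kdv}
F'=yF+\delta F,\qquad(2y\partial_y+1)F''=y\bigl(u'F'+2uF''+\tfrac14F''''\bigr).
\end{equation}
Give $y$ the weight $1$ and $t_a$ the weight $2-2a$. Order the monomials in $t$ by their degree and then by the sum of their indices. Let $S=\log F$. At $t=0$ it equals $y^3/24-2\log y$, and for dimension reasons all its weights are divisible by $3$. The genus $0$ part $u_0$ of $u$ has weight $2$, and the rest has weight $\le-4$.

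We claim that $S$ has weights $\le3$, and argue by induction on the monomial. If it contains $t_0$, this follows from $S'=y+\delta S$. Otherwise only positive powers of $y$ matter. Divide the second equation in \eqref{kdv} by $F$ and eliminate $\partial_0$ using $S'=y+\delta S$. The coefficient $\gamma(y)$ of our monomial in $S$ then enters only through $2y^3\partial_y\gamma$, and all other terms have weight $\le5$ by induction. This proves the claim.

Write $S=S_3+S_0+\cdots$ by weight. Put $z=S_3'$, $U=\partial_yS_3$ and $\cD=\partial_y-\frac z4\partial_0$. The two leading orders of \eqref{kdv} are
$$
U=u_0+\frac{z^2}8,\qquad
4\frac{\partial_yz}z+\frac1y+2\partial_yS_0=\frac{u_0'}z+\frac{zS_0'}2+\frac{5z'}4.
$$
The first equation gives $\cD z=u_0'$, $\cD U=0$ and $\cD(\partial_yz)=\frac14z'\partial_yz$. The second then says that $\cD$ kills $2S_0-\log\bigl(\partial_yz/(yz^3)\bigr)$. This series has weight $0$ and is also killed by $\delta-\partial_0$.

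In a series killed by both operators, the first non-zero monomial contains no $t_0$ and its coefficient does not depend on $y$. So it has weight $\le0$, with equality only for a power of $t_1$. On the $t_1$-axis the dilaton equation gives $e^{S_0}=(1-t_1)y^{-2}$ and $z=y/(1-t_1)$, and our series vanishes there. Hence
$$e^{2S_0}=\frac{\partial_yz}{yz^3}.$$
Similarly
$$\partial_bS_3=\frac1{b!}\int_0^z\Bigl(U-\frac{v^2}8\Bigr)^b\,dv.$$
Indeed, $\cD$ sends both sides to $\partial_bu_0=u_0^bu_0'/b!$, and $\partial_0-\delta$ lowers $b$ by one on both sides. Since the weight $2b+1$ is positive, they agree by induction on $b$.

For $t_0=t_1=0$ we have $u_0=0$, and therefore
$$
\partial_bS_3=4^{-b}D_bz^{2b+1},\qquad y=z-\sum_{a\ge2}4^{1-a}D_{a-1}t_az^{2a-1}.
$$
The second formula is the string equation. Now $S_3$ is odd in $y$ and $e^{S_0}$ is even. So the part of highest weight of $\prod\partial_{s_{b_j}}\bigl(F(y;t+s)F(-y;t-s)\bigr)$ at $s=0$ is $e^{2S_0}\prod2\partial_{b_j}S_3$. Its weight is $n-4+2\sum b_j$, which is that of $y^{m-1}\prod t_{a_i}$. Changing the variable from $y$ to $z$, we obtain
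$$
\Sigma_-=2^n\prod_j4^{-b_j}D_{b_j}\cdot\prod_i\partial_{a_i}\operatorname*{Res}_{z=0}\frac{z^{2\sum b_j+n-3}\,dz}{y^{m+1}}\bigg|_{t=0}.
$$
Carrying out the differentiation gives \eqref{goal}.
\end{proof}

\begin{prop}\label{integrals}
Let $(k,n,r)=(6,4,0)$ and $\cO=\Z_{(691)}$. Then $\int_{\Rb}\ch_{11}\gamma\in691\,\cO$ for all $\gamma\in\cO[\lambda_1,\dots,\lambda_7]$, whereas $\int_{\Rb}\lambda_7\lambda_6\ch_5\ch_1$ is a unit in $\cO$.
\end{prop}

\begin{proof}
The stack $\Rb$ is smooth and its stabilizers have order prime to $691$. So $\int P_{11}\gamma\in\cO$, and the first claim follows from $B_{12}=-691/2730$.

The class $\varepsilon=\lambda_7\lambda_6=13!\ch_{13}$ vanishes where the Prym variety has a torus part or is a non-trivial product. When we expand $P_1$ and $P_5$ by \eqref{chiodo} in the presence of $\varepsilon$, the only surviving boundary term is therefore the one with a ramified non-separating node. (A rational tail carrying $\tau_2$ and one branch point contributes zero for dimension reasons.) Thus
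$$
\la\varepsilon P_5P_1\upsilon_0^4\ra_6=\la\varepsilon P_5\tau_2\upsilon_0^4\ra_6+2\la\varepsilon P_5\upsilon_1\upsilon_0^3\ra_6-\tfrac12\la\varepsilon P_5\upsilon_0^6\ra_5.
$$
Put $C=(2^{14}-1)/(12\cdot4^6)$ and $c=-\frac{31}{32}$. We have $\sum_{i+j=4}(-1)^iD_iD_j=\frac1{4725}$. Put
$$
u=(14-4c)D_5+\frac{4c}{4725}=\frac{17}{18900},\qquad v=D_1D_5-D_6=\frac{10}{39}D_5.
$$
By \eqref{chiodo} and Proposition~\ref{psi}, the three brackets on the right are $C(\frac{14}3u+14v)$, $C(\frac13u+cv)$ and $C(4u-8cD_5)$. Hence
$$
\int_{\Rb}\varepsilon P_5P_1=C\Bigl(\frac{10}3u+\frac{193}{16}v-\frac{31}8D_5\Bigr)=\frac{79}{27027}\,C.
$$
This is a unit in $\cO$, and so are $B_2$ and $B_6$.
\end{proof}

\begin{rem}
Lemma~\ref{prym} gives a check on this computation. With $p_m=m!\ch_m$ one has $\sigma\varepsilon(p_3^2+2p_5p_1)=0$ in $R_7$, so the integral of $\varepsilon(p_3^2+2p_5p_1)$ over $\Rb$ must be divisible by $691$. The method above gives $\int\varepsilon P_3^2=\frac{2633}{405405}C$, and indeed
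$$
\int_{\Rb}\varepsilon(p_3^2+2p_5p_1)=\frac{141\cdot691}{27027\cdot1512000}\,C.
$$
\end{rem}

\end{document}
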